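\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
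\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bw}{{\textstyle\bigwedge}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}

\title[Steinberg modules and the Broadhurst--Kreimer conjecture]{Steinberg modules and a reduction of\\ the Broadhurst--Kreimer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Charlton, Radchenko and Rudenko conjectured that a certain explicit $\GL_m(\Z)$-module is generated by one explicit element. Assuming their conjecture, we prove that in every depth the period polynomial relations are the only relations among the depth one generators of the depth-graded motivic Lie algebra. We further prove that the Broadhurst--Kreimer formula is then an upper bound in all weights and depths, and that it is exact in all depths as soon as it is exact in depth four. The main tool is an unconditional formula for the homology of $\GL_m(\Z)$ with coefficients in the Steinberg module tensored with a large symmetric power.
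\end{abstract}

\maketitle

\section{Introduction}
This paper is about the question of how far the depth of a multiple zeta value can be lowered. The evaluations of Bachmann and Charlton \cite{BC} are extreme instances of such a reduction: a checkerboard Schur multiple zeta value with entries $1$ and $3$ is a sum of multiple zeta values of large depth, and yet it is a polynomial in values of depth one. How many reductions exist altogether is predicted by a conjecture of Broadhurst and Kreimer \cite{BK}.

Let $\A$ be the algebra of motivic multiple zeta values modulo $\zeta^{\mathfrak m}(2)$, and let $D_m\A_w$ be the span of those of weight $w$ and depth at most $m$. Write $s_w$ for the dimension of the space of cusp forms of weight $w$ for $\SL_2(\Z)$, and set
\[
\OO=\frac{s^3}{1-s^2}\,,\qquad \bS=\sum_{w}s_w\,s^w=\frac{s^{12}}{(1-s^4)(1-s^6)}\,.
\]
The motivic form of the conjecture reads
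\begin{equation}\label{eq:bk}
\sum_{w,m\geq0}\dim\big(\gr^D_m\A_w\big)\,s^wt^m\overset{?}{=}\frac{1}{1-\OO t+\bS t^2-\bS t^4}\,.
\end{equation}
At $t=1$ this is a theorem of Brown \cite{B1}. The left-hand side is the Hilbert series of the enveloping algebra of the depth-graded motivic Lie algebra $\fd$. This Lie algebra has elements $\bar\sigma_3,\bar\sigma_5,\dots$ in depth one, whose quadratic relations are given by the even period polynomials of cusp forms. The first of them is Ihara's relation
\[
\{\bar\sigma_3,\bar\sigma_9\}-3\{\bar\sigma_5,\bar\sigma_7\}=0\,.
\]
Brown \cite{B2} explained \eqref{eq:bk} by conjecturing that there are no further relations, and that each cusp form also gives a generator in depth four. Reformulations in terms of distributivity and Koszulness are due to Carr, Gangl and Schneps \cite{CGS} and to Enriquez and Lochak \cite{EL}.

In a different direction, Goncharov \cite{G1,G2} related depth $m$ to the cohomology of $\GL_m(\Z)$. He used this to treat the double shuffle version of \eqref{eq:bk} for $m\leq3$, and Horozov \cite{H} computed the relevant cohomology for $m=4$. To our knowledge, the published results valid in all weights do not go beyond depth three. It is also remarked in \cite{B2} that the relation between Goncharov's approach and Brown's conjecture is not understood.

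We connect the two in all depths. The link is a conjecture of Charlton, Radchenko and Rudenko \cite{CRR} on the Steinberg module, which they made with a view to the conjectures of Rognes and of Church, Farb and Putman. The part which we need (Conjecture \ref{conj:crr}) concerns only words in bases of $\Z^m$, and involves neither zeta values nor modular forms. Assuming it, we prove the following in Theorem \ref{thm:main}.
\begin{enumerate}[i)]
\item The period polynomial relations generate all relations among the $\bar\sigma_{2n+1}$, and they have no syzygies.
\item The dimension of $D_m\A_w$ is at most the one predicted by \eqref{eq:bk}, for all $w$ and $m$.
\item If \eqref{eq:bk} holds for the coefficient of $t^4$, then it holds identically, and $\fd$ has generators and relations exactly in the weights and depths predicted by Brown.
\end{enumerate}
This falls short of a proof of \eqref{eq:bk}, since we prove neither Conjecture \ref{conj:crr} nor the case of depth four.

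The arithmetic input is unconditional. It is a formula (Theorem \ref{thm:homology}) for the homology of $\GL_m(\Z)$ with coefficients in $\St\otimes\Sym^k$, valid for all $m$ and all even $k>m$, in terms of elliptic cusp forms and groups of smaller rank. It rests on the work of Franke \cite{F}, which has also been applied near the top degree with trivial coefficients by Deng \cite{D}.

\section{The Steinberg algebra}\label{sec:st}

In this section we state our hypothesis and derive from it that the Steinberg algebra of $\Z$ is Koszul. For fields, Koszulness is a theorem of Miller, Nagpal and Patzt \cite{MNP}, see also \cite{MPW}. Unless stated otherwise, all vector spaces are over $\Q$, and we write $\Gamma_m=\GL_m(\Z)$.

A \emph{lattice module} assigns a complex $F(\Lambda)$ to every lattice $\Lambda$, functorially in isomorphisms. Lattice modules have the symmetric tensor product
\begin{equation}\label{eq:day}
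(F\otimes F')(\Lambda)=\bigoplus_{\Lambda=W\oplus W'}F(W)\otimes F'(W')\,.
\end{equation}
We also use \eqref{eq:day} for complexes which are graded by the direct summands of one fixed lattice. Algebras, Hopf algebras and Lie coalgebras in this section refer to this product. A \emph{line} is a summand of rank one, and we denote it by either of its generators.

For $\Lambda$ of rank $m$ let $\St(\Lambda)$ be the Steinberg module of $\Lambda_\Q$, placed in cohomological degree $m$. By \cite{AR} it is spanned by the apartments $[v_1,\dots,v_m]$ of bases of $\Lambda$. Concatenation of apartments makes $\St$ a graded commutative algebra. For a line $v$ there is a residue
\[
\partial_v\colon\St(\Lambda)\to\St(\Lambda/v)\,,\qquad [v,v_2,\dots,v_m]\mapsto[\bar v_2,\dots,\bar v_m]\,,
\]
which kills the apartments not containing $v$. By the Solomon--Tits theorem, an element of $\St(\Lambda)$ is determined by its coefficients on the flags opposite to a fixed flag. Hence
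\begin{equation}\label{eq:st}
\text{an element whose residues vanish at all lines outside a hyperplane is zero.}
\end{equation}

Let $A$ be a connected graded commutative algebra whose rank $m$ part lies in degree $m$. Its bar complex has the terms $A(W_1)\otimes\dots\otimes A(W_r)$, with $W_i\neq0$ and total rank $m$, in degree $m-r$. Its cohomology in degree zero is a Hopf algebra $K_A$ of words, with shuffle product and deconcatenation. The indecomposables of $K_A$ form a Lie coalgebra $L_A$, which embeds into the space of words modulo shuffles. We call $A$ \emph{Koszul} if the bar complex has no other cohomology. In this case the twisted tensor product $A\otimes K_A$ is a free resolution of $\Q$, and the map $\bw^\bullet L_A\to A$ from the Chevalley--Eilenberg complex is a quasi-isomorphism (see \cite{LV}).

We put $L=L_{\St}$. Explicitly, $K_{\St}(\Lambda)$ consists of those combinations of words $[v_1|\cdots|v_m]$ in bases of $\Lambda$ which become zero when any two adjacent positions are multiplied in $\St$. The space $L(\Lambda)$ is its image modulo shuffles.

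\begin{definition}
An \emph{affine basis} of $\Lambda$ is a tuple $p=(p_0,\dots,p_m)$ of points, considered up to translation, such that $p_1-p_0,\dots,p_m-p_0$ is a basis. Its \emph{correlator} $C(p)\in L(\Lambda)$ is given by $C(p_0,p_1)=[p_1-p_0]$ and
\begin{equation}\label{eq:cob}
\delta C(p_0,\dots,p_m)=\sum_{j=0}^m\sum_{i=1}^{m-1}C(p_j,\dots,p_{j+i})\wedge C(p_j,p_{j+i+1},\dots,p_{j+m})\,,
\end{equation}
where the indices are taken modulo $m+1$.
\end{definition}

In other words, $C(p)$ is the symbol of Goncharov's correlator of independent variables $x_0,\dots,x_m$, with each letter $x_i-x_j$ replaced by the line $p_i-p_j$. It lies in $L(\Lambda)$ because $[a,b]+[b,c]+[c,a]=0$ whenever $a+b+c=0$.

\begin{example}\label{ex:rank2}
For a basis $a,b$ of $\Z^2$ we have
\[
C(0,a,a+b)=[b\,|\,a]+[a\,|\,a+b]+[a+b\,|\,b]=-C(0,b,a+b)\,.
\]
The space $L(\Z^2)$ is the cycle space of the Farey graph, and the correlators are its triangles, which form a basis. All relations among correlators of rank two thus follow from the one above and from antisymmetry in the three points.
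\end{example}

\begin{conjecture}[Charlton--Radchenko--Rudenko]\label{conj:crr}
For every $m\geq1$ the space $L(\Z^m)$ is spanned by correlators.
\end{conjecture}

This follows from \cite[Conjecture 3]{CRR}. That conjecture asserts in particular that $K_{\St}(\Z^m)$ is generated over $\Gamma_m$ by the truncated symbol of $\operatorname{Li}_{1,\dots,1}$, which is a correlator up to sign and products.

\begin{lemma}\label{lem:large}
Let $A\to A'$ be a morphism of Koszul algebras such that $L_A\to L_{A'}$ is surjective. Then $A'\otimes^{\mathbf L}_A\Q$ has cohomology only in degree zero.
\end{lemma}
\begin{proof}
The map $K_A\to K_{A'}$ is a surjection of connected Hopf algebras. By \cite[\S4]{MM} we get $K_A\cong K_{A'}\otimes X$ as a $K_{A'}$-comodule, with $X$ in degree zero. Therefore $A'\otimes^{\mathbf L}_A\Q=A'\otimes K_A\cong(A'\otimes K_{A'})\otimes X\simeq X$.
\end{proof}

\begin{proposition}\label{prop:koszul}
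If Conjecture \ref{conj:crr} holds, then $\St$ is Koszul.
\end{proposition}
\begin{proof}
Write $\St_\Lambda=\bigoplus_{W\subset\Lambda}\St(W)$, graded by the summands of $\Lambda$. We show by induction on the rank of $\Lambda$ that it is Koszul, adding one line at a time in the order given by the Euclidean algorithm.

Choose a surjection $\lambda\colon\Lambda\to\Z$, and well-order the lines of $\Lambda$ so that $|\lambda|$ is non-decreasing. For an initial segment $S$ which contains all lines of $\ker\lambda$, let $A_S\subset\St_\Lambda$ be the subalgebra generated by $S$. We claim that
\begin{equation}\label{eq:AS}
A_S(W)=\{x\in\St(W)\mid\partial_vx=0\text{ for all lines }v\subset W,\ v\notin S\}\,.
\end{equation}
The inclusion $\subset$ and the case $W\subset\ker\lambda$ are clear. Otherwise let $x\neq0$ lie in the right-hand side, and let $v$ be the last line with $\partial_vx\neq0$. By \eqref{eq:st} we have $\lambda(v)\neq0$. Write $\partial_vx$ as a combination of apartments of bases of $W/v$, and lift their vectors to $v_i\in W$ with $0\leq\lambda(v_i)<|\lambda(v)|$. Subtracting the corresponding combination of the $[v,v_2,\dots]\in A_S(W)$ leaves residues only at earlier lines. The claim follows by induction on $v$.

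For the smallest segment, $A_S=\St_{\ker\lambda}$ is Koszul, and Koszulness is preserved by increasing unions. So suppose that $A_S$ is Koszul, let $u$ be the next line, and put $\bar\Lambda=\Lambda/u$. By \eqref{eq:AS} and the lifting just used, $\partial_u$ identifies $A_{S\cup\{u\}}/A_S$ with $\St_{\bar\Lambda}$, shifted by one degree.

For a summand $\bar W$ of $\bar\Lambda$ put $B(\bar W)=\bigoplus_WA_S(W)$, where $W$ runs over the summands of $\Lambda$ which map isomorphically onto $\bar W$. Then $B$ is a Koszul algebra, because its bar complex is a direct sum of components of that of $A_S$. The projection gives a morphism $B\to\St_{\bar\Lambda}$. At most one member of a direct sum decomposition contains $u$. Hence the bar complex of $A_{S\cup\{u\}}$ modulo that of $A_S$ is the two-sided bar complex which computes
\begin{equation}\label{eq:twosided}
\Q\otimes^{\mathbf L}_B\St_{\bar\Lambda}\otimes^{\mathbf L}_B\Q=\St_{\bar\Lambda}\otimes^{\mathbf L}_{B\otimes B}\Q\,.
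\end{equation}
Every affine basis of a summand $\bar W$ lifts to points $p_i\in\Lambda$ with $0\leq\lambda(p_i)<|\lambda(u)|$. All lines $p_i-p_j$ then belong to $S$, so that $C(p)\in L_B$. By Conjecture \ref{conj:crr} the map $L_B\to L_{\St_{\bar\Lambda}}$ is therefore surjective. Lemma \ref{lem:large}, applied to $B\otimes B\to\St_{\bar\Lambda}$, shows that \eqref{eq:twosided} is concentrated in degree zero. Thus $A_{S\cup\{u\}}$ is Koszul.
\end{proof}

\begin{remark}
Koszulness of $\St$ is the rational homological form of Rognes' connectivity conjecture for $\Z$, see \cite{MPW}. That conjecture was made for all Euclidean and local rings, and counterexamples to it have been announced in \cite{X}. We only use the ring $\Z$ and rational coefficients, and we know of no counterexample to Conjecture \ref{conj:crr}.
\end{remark}

\section{Depth-graded multiple zeta values as coinvariants}\label{sec:mzv}

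Let $\cL$ be the Lie coalgebra of indecomposables of $\A$, so that $\fd$ is the graded dual of $\gr^D\cL$. For $m,k\geq1$ put
\[
\fl_{m,k}=\big(L(\Z^m)\otimes\Sym^k\Q^m\big)_{\Gamma_m}\,.
\]
The cobracket of $L$ and the isomorphisms $\Sym(W\oplus W')=\Sym W\otimes\Sym W'$ make $\fl=\bigoplus\fl_{m,k}$ a Lie coalgebra, where terms having a factor with $k=0$ are dropped. We will show that $\fl$ maps onto $\gr^D\cL$. The proof goes through polylogarithms on a torus, and it is an integral counterpart of \cite[Theorem 2]{CRR}, in which roots of unity are allowed.

We use the Lie coalgebra $\cL^{\rm f}(F)$ of formal multiple polylogarithms of a field $F$, with the following properties from \cite{CMRR}.
\begin{enumerate}[i)]
\item In weight $n$ it is spanned by cyclically symmetric elements $\Cor(x_0,\dots,x_n)$ with $x_i\in F$, whose cobracket has the form \eqref{eq:cob}. In weight one it is $F^\times_\Q$, with $\Cor(x_0,x_1)=\log(x_1-x_0)$. For $n\geq2$ correlators are invariant under affine maps. Moreover $\Cor(x,\dots,x)=\Cor(1,0,\dots,0)=0$.
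\item For $c\in F$ there is a specialization $\cL^{\rm f}(F(z))\to\cL^{\rm f}(F)$ at $z=c$. It evaluates the entries after an affine rescaling which makes their values finite and not all equal. An element of $\cL^{\rm f}(F(z))$ of weight $n\geq2$ with zero cobracket lies in $\cL^{\rm f}(F)$.
\item There is a motivic realization of $\cL^{\rm f}(\Q)$. Under it, $\Cor(x_1,\dots,x_{n+1})-\Cor(x_0,\dots,x_n)$ becomes the iterated integral $I(x_0;x_1,\dots,x_n;x_{n+1})$ modulo products.
\end{enumerate}
By iii) and induction on $m$, the space $D_m\cL$ is spanned by the motivic correlators with entries $0$ and $1$ which have at most $m+1$ entries equal to $1$.

Fix $\Lambda=\Z^m$ and $F=\Q(z_1,\dots,z_m)$, and write $z^v$ for the monomial with exponent $v\in\Lambda$.

\begin{definition}
Let $p=(p_0,\dots,p_r)$ be an affine basis of a summand $W$ of rank $r\geq1$, and let $v_i=p_{i+1}-p_i$ with indices modulo $r+1$. For $a\in\Z_{\geq0}^{r+1}$ put
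\begin{align*}
Z(p;a)&=\Cor\big(z^{p_0},\{0\}^{a_0},\dots,z^{p_r},\{0\}^{a_r}\big)\in\cL^{\rm f}(F)\,,\\
c(p;a)&=C(p)\otimes\prod_{i=0}^r\frac{v_i^{a_i}}{a_i!}\in L(W)\otimes\Sym W_\Q\,.
\end{align*}
Both have weight $r+\sum a_i$. Let $\cP(0)\cong\Lambda_\Q$ be the span of the $\log z^v$. Let $\cP(W)$ be spanned by $\cP(0)$ and the $Z(p;a)$ attached to all summands of $W$. We filter $\cP=\cP(\Lambda)$ by the rank of $W$.
\end{definition}

In weight one, $Z(p;a)$ depends on the translation of $p$, but only modulo $\cP(0)$.

\begin{proposition}\label{prop:torus}
If Conjecture \ref{conj:crr} holds, then $c(p;a)\mapsto Z(p;a)$ defines linear maps
\[
L(W)\otimes\Sym W_\Q\longrightarrow\cP(W)\Big/\sum_{W'\subsetneq W}\cP(W')\,.
\]
Together they give an isomorphism from $G=\Lambda_\Q\oplus\bigoplus_{W\neq0}L(W)\otimes\Sym W_\Q$ to $\gr\cP$.
\end{proposition}
\begin{proof}
We first compute $\delta Z(p;a)$. Each term cuts the cyclic word from an entry to a gap. A piece with only one non-zero entry vanishes, unless it has weight one and so lies in $\cP(0)$. Hence $\delta Z(p;a)$ lies in the span $\mathcal Q(W)$ of all $\cP(W_1)\wedge\cP(W_2)$ for which $W_1\oplus W_2$ is a summand of $W$.

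The cuts starting at a zero have total rank $r-1$. The cuts from $z^{p_j}$ into the $i$-th block of zeros distribute these zeros over the two new sides $p_j-p_i$ and $p_{i+1}-p_j$. For $i\neq j-1,j$ this matches the binomial expansion of $v_i^{a_i}/a_i!$. The cuts with $i\in\{j-1,j\}$ add up to $\sum_jZ(p;a-e_j)\wedge\log z^{v_j}$, where $e_j$ is the $j$-th unit vector. So the part of rank $r$ is the image of $\delta c(p;a)$, where $G$ has the cobracket
\[
\delta(x\otimes g)=\delta x\otimes g+x\otimes dg\,,\qquad d\colon\Sym W_\Q\to\Sym W_\Q\otimes\Lambda_\Q\,,
\]
and $d$ is the de Rham differential. The complex $\bw^\bullet G$ contains the direct sum of the subcomplexes
\[
U(W)=\big(\bw^\bullet L\big)(W)\otimes\big(\Sym W_\Q\otimes\bw^\bullet\Lambda_\Q\big)\,.
\]
By Proposition \ref{prop:koszul} and the Poincar\'e lemma, the cohomology of $U(W)$ is $\St(W)\otimes\bw^\bullet(\Lambda/W)_\Q$. In particular,
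\begin{equation}\label{eq:pure}
\text{in weight $n$, the complex $U(W)$ has cohomology only in degree $n$.}
\end{equation}

We now use induction on the weight $n$. The case $n=1$ holds because the $1-z^v$ are multiplicatively independent modulo monomials. Let $n\geq2$. By induction, in weights less than $n$ the space $\cP$ has a basis such that every $\cP(W)$ is spanned by a subset of it. Let $\xi$ be a combination of the $Z(p;a)$ attached to $W$ such that the same combination of the $c(p;a)$ vanishes. Then $\delta\xi\in\mathcal Q(W)$ has total rank less than $r$. We claim that $\delta\xi=\delta\eta$ for some $\eta\in\sum_{W'\subsetneq W}\cP(W')$.

For $n\geq3$, the leading part of $\delta\xi$ is a sum of $2$-cocycles in complexes $U(W')$ with $W'\subsetneq W$. By \eqref{eq:pure} they are coboundaries of elements of $L(W')\otimes\Sym W'_\Q$. These elements are combinations of the $c(p';a')$ by Conjecture \ref{conj:crr}. Subtracting the corresponding $Z(p';a')$ from $\xi$ lowers the total rank of $\delta\xi$, and the claim follows by repeating this.

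For $n=2$, by Example \ref{ex:rank2} there are two cases. Either $\xi$ expresses the antisymmetry of a correlator, and then $\delta\xi=0$. Or $\xi=\Cor(1,x,xy)+\Cor(1,y,xy)$ with monomials $x,y$, and then
\[
\delta\xi=x\wedge(1-x)+y\wedge(1-y)-xy\wedge(1-xy)\,.
\]
Since $\delta\Cor(1,0,x)=(1-x)\wedge x$, the claim holds here as well.

By property ii), the element $\xi-\eta$ is constant. Specializing successively at $z_1=0,\dots,z_m=0$ sends every $Z(p;a)$ of weight $n$ to $\Cor(1,0,\dots,0)=0$. Hence $\xi=\eta$, and our maps are well-defined. They are clearly surjective. An element of weight $n$ in the kernel of $G\to\gr\cP$ is a $1$-cocycle by induction, so it vanishes by \eqref{eq:pure}.
\end{proof}

\begin{corollary}\label{cor:embed}
Assume Conjecture \ref{conj:crr}, and let $\fg$ be the graded dual of $\fl$. Then $\fd$ is a Lie subalgebra of $\fg$, where bidegree $(m,k)$ corresponds to depth $m$ and weight $m+k$. The two agree in depth one.
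\end{corollary}
\begin{proof}
Take $W=\Lambda$ and weight $m+k$ in Proposition \ref{prop:torus}, and specialize at $z_1=\dots=z_m=1$. As $k>0$, every $Z(p;a)$ of this weight has an entry $0$, so it specializes to $\Cor(1,\{0\}^{a_0},\dots,1,\{0\}^{a_r})$. Its realization lies in $D_r\cL$ and does not depend on $p$. We obtain a surjection $\fl_{m,k}\to\gr^D_m\cL_{m+k}$. It respects cobrackets by the description of the cuts above, because pieces without a zero now vanish. For the same reason $\gr_m^D\cL_m=0$. Finally, $\fl_{1,k}$ and $\gr_1^D\cL_{k+1}$ are both one-dimensional for even $k$, and zero for odd $k$.
\end{proof}

\section{Steinberg homology with symmetric power coefficients}\label{sec:hom}

We now turn to the homology of $\Gamma_m$. We abbreviate $\St_m=\St(\Z^m)$, and write $\Sym^k$ and $\bw^j$ for the powers of the standard representation. Since $-1$ acts trivially on $\St_m$, only even $k$ and $j$ give non-zero homology. The next theorem and lemma do not depend on Conjecture \ref{conj:crr}.

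\begin{theorem}\label{thm:homology}
Let $m\geq1$, let $k>0$ be even, and suppose that $k>m$ or $m\leq3$. Then for all $i$
\begin{align*}
\dim H_i\big(\Gamma_m;\St_m\otimes\Sym^k\big)={}&\dim H_i\big(\Gamma_{m-1};\St_{m-1}\big)\\
&+\sum_{j=0}^{m-2}s_{k+j+2}\,\dim H_{i-j}\big(\Gamma_{m-2};\St_{m-2}\otimes\bw^j\big)\,.
\end{align*}
\end{theorem}
\begin{proof}
Let $\sF_m$ be the space of automorphic forms on $\Gamma_m\backslash\GL_m(\R)$, where polynomials in $\log|\det|$ are allowed. The dualizing module of $\Gamma_m$ is $\St_m\otimes\det^{m-1}$, in dimension $\binom m2$ (see \cite{BS,PS}). The automorphism $g\mapsto{}^tg^{-1}$ preserves $\St_m$ and replaces an algebraic representation $E$ by its dual. So Franke's theorem \cite[Theorem 18]{F}, that cohomology is computed by automorphic forms, gives
\begin{equation}\label{eq:franke}
H_i(\Gamma_m;\St_m\otimes E)_\C\cong\Ext^{\binom m2-i}_{(\mathfrak{gl}_m,{\rm O}(m))}\big(E\otimes\sgn^{m-1},\sF_m\big)\,.
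\end{equation}
Only forms with the generalized infinitesimal character of $E$ contribute. We shift all infinitesimal characters and exponents by $(m-1)/2$. For $E=\Sym^k$ the infinitesimal character is then the set
\[
T=\{0,1,\dots,m-2\}\cup\{b\}\,,\qquad b=m-1+k\,.
\]

We decompose this part of $\sF_m$ by cuspidal support. A support consists of cuspidal representations $\pi_1,\dots,\pi_r$ of level one, whose infinitesimal characters $T_1,\dots,T_r$ form a partition of $T$. The exponent of $\pi_i$ is the mean $c_i$ of $T_i$. By Clozel's purity lemma \cite[Lemme 4.9]{C}, the set $T_i$ is symmetric about $c_i$. Say that $b\in T_1$, and put $n=|T_1|$.

If $n\geq3$, the two smallest elements of $T_1$ lie in $[0,m-2]$, and by symmetry they differ by at least $k+1$. This contradicts our assumption. Hence either $T_1=\{b\}$, or $T_1=\{m-2-j,b\}$ with $0\leq j\leq m-2$. In the second case $\pi_1$ comes from one of the $s_{k+j+2}$ eigenforms of weight $k+j+2$. This forces $k>m$, because for $k\leq m\leq3$ the weight is less than $12$. In both cases we find
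\begin{equation}\label{eq:gap}
c_1-\tfrac{n-1}{2}>(m-2)+1\,.
\end{equation}

Let $\sF(\pi_1)$ be the sum of the components whose support contains $\pi_1$. Let $\sF'$ be the part of $\sF_{m-n}$ with infinitesimal character $T'=T\setminus T_1$, and let $P$ be the standard parabolic subgroup of type $(n,m-n)$. We claim that forming Eisenstein series gives an isomorphism
\begin{equation}\label{eq:eis}
{\rm Eis}_P\colon\Ind_P^{\GL_m}\big((\pi_1\otimes\C[\log|\det|])\boxtimes\sF'\big)\xrightarrow{\ \sim\ }\sF(\pi_1)\,,
\end{equation}
where the induction is normalized. For $n=m$ there is nothing to show, so let $n<m$.

First we check convergence. Each cuspidal exponent of a form in $\sF'$ arises from a permutation of $T'$ by averaging over blocks, so it is dominated by the decreasing arrangement of $T'$. Cuspidal exponents control the growth on Siegel sets \cite[I.4.1]{MW}. The form is therefore majorized by spherical Borel Eisenstein series whose parameters are arbitrarily close to this arrangement and have successive differences greater than $1$. If $n=2$, the forms in $\pi_1$ are majorized in the same way, with parameters close to $(c_1+\frac12,c_1-\frac12)$. By \eqref{eq:gap} the concatenated parameters still have successive differences greater than $1$. Thus ${\rm Eis}_P$ converges absolutely by Godement's criterion \cite[II.1.5]{MW}. It also converges locally uniformly on holomorphic families of forms with nearby exponents.

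The constant term of ${\rm Eis}_P(f)$ along $P$ is $f$, plus terms in which $\pi_1$ has been moved out of the first factor. Since $c_1$ exceeds all other $c_i$, these terms have a smaller exponent on the centre of $\GL_n$. Hence \eqref{eq:eis} is injective.

For surjectivity we use \cite[Theorem 1.4]{FS}. It says that the component with a given support, ordered so that $c_1\geq\dots\geq c_r$, is spanned by the Taylor coefficients at $(c_1,\dots,c_r)$ of the cuspidal Eisenstein series, multiplied by a polynomial which clears their poles. By induction in stages, such a series is ${\rm Eis}_P$ of a cuspidal Eisenstein series on the Levi subgroup of $P$. We clear the poles of the latter. By locally uniform convergence, taking Taylor coefficients then commutes with ${\rm Eis}_P$. This proves \eqref{eq:eis}.

It remains to compute the $\Ext$ groups of the induced module. Let $\fn=V_1\otimes V_2^\vee$ be the nilradical of $P$, where $V_1$ and $V_2$ are the standard representations of the two factors. By Shapiro's lemma and Kostant's theorem \cite[III.3]{BW}, exactly one constituent of $H_*(\fn;E)$ contributes. It lies in degree $\ell=\#\{(x,y)\in T_1\times T'\mid x>y\}$, and it is
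\begin{alignat*}{3}
&V_1^{\otimes(m-1+k)}\boxtimes\det V_2^{-1}\,,&\quad&\ell=m-1\,,&\quad&\text{if }n=1\,,\\
&\big(\Sym^{k+j}V_1\otimes\det V_1^{m-2-j}\big)\boxtimes\big(\bw^jV_2\otimes\det V_2^{-2}\big)\,,&&\ell=2(m-2)-j\,,&&\text{if }n=2\,.
\end{alignat*}
We twist by $\sgn^{m-1}$ and apply \eqref{eq:franke} to the second factor.

For $n=1$ the first factor is trivial on $\Gamma_1$ and contributes one dimension in degree zero. The second factor is $\det^{m-2}$ on $\Gamma_{m-1}$. As $\binom m2-\ell=\binom{m-1}2$, this gives the first term of the formula.

For $n=2$ each eigenform contributes one dimension in degree one, by the Eichler--Shimura isomorphism. The second factor is $\bw^j\otimes\det^{m-3}$ on $\Gamma_{m-2}$. As $\binom m2-\ell-1=\binom{m-2}2+j$, this gives the remaining terms.
\end{proof}

\begin{example}\label{ex:small}
The groups $H_i(\Gamma_m;\St_m)$ with $m\leq3$ vanish, apart from a copy of $\Q$ for $(m,i)=(0,0),(1,0),(3,3)$. Moreover $H_*(\Gamma_2;\St_2\otimes\bw^2)$ is $\Q$ in degree one. For even $k>4$ the non-zero groups $H_i(\Gamma_m;\St_m\otimes\Sym^k)$ with $m\leq4$ are therefore among the following, in agreement with \cite{G2} and \cite{H}.
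\begin{center}
\begin{tabular}{c|cccc}
$(m,i)$ & $(1,0)$ & $(2,0)$ & $(3,0)$ & $(4,3)$\\ \hline
dimension & $1$ & $1+s_{k+2}$ & $s_{k+2}$ & $1+s_{k+4}$
\end{tabular}
\end{center}
Once the multiples of classes with trivial coefficients are removed, as we do next, the dimensions $1$, $s_{k+2}$, $0$ and $s_{k+4}$ remain. These are the coefficients of $\OO t$, $\bS t^2$ and $\bS t^4$ in \eqref{eq:bk}.
\end{example}

Let $E$ stand for either $\Sym^\bullet$ or $\bw^\bullet$. Then
\[
H^E=\bigoplus_{m,k,i}H_i(\Gamma_m;\St_m\otimes E^k)
\]
is a graded commutative algebra, where $H_i(\Gamma_m;-)$ has degree $m-i$. Denote its part with $k=0$ by $H^\Q$.

\begin{lemma}\label{lem:free}
$H^E$ is a free module over $H^\Q$.
\end{lemma}
\begin{proof}
We use the coproduct of \cite{AMP} and \cite{BCGP}, with coefficients. It is induced by the map $\St(\Lambda)\to\bigoplus_W\St(W)\otimes\St(\Lambda/W)$ which sends $[v_1,\dots,v_m]$ to the sum of the $\pm[v_I]\otimes[\bar v_{I^c}]$ over all subsets $I$, with shuffle signs. Together with the projections $E(\Lambda)\to E(\Lambda/W)$ and Shapiro's lemma, it gives a map $\Delta\colon H^E\to H^\Q\otimes H^E$. Both ingredients are compatible with direct sums of pairs $W\subset\Lambda$, so $\Delta$ is multiplicative.

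Let $\bar H=H^E/H^\Q_+H^E$, and choose a homogeneous section $\bar H\to H^E$. Multiplication $H^\Q\otimes\bar H\to H^E$ is surjective. Compose it with $\Delta$ and with the projection to $H^\Q\otimes\bar H$. This sends $h\otimes x$ to $h\otimes x$ plus terms whose second factor has smaller rank. Hence the multiplication is also injective.
\end{proof}

For the rest of this section we assume Conjecture \ref{conj:crr}, and we construct a cochain algebra for $\bar H$. There is a quasi-isomorphism $\Sym(Y)\to\bw^\bullet L$ of differential graded commutative algebras in lattice modules with the following property. For the linear part of the differential, $Y(\Z^m)$ is a projective resolution over $\Q[\Gamma_m/\pm1]$ of $L(\Z^m)$, placed in degrees $\leq1$.

Indeed, suppose that $Y$ has been constructed in ranks less than $m$. Filtering by word length shows that $\Sym^{\geq2}(Y)\to\bw^{\geq2}L$ is a quasi-isomorphism in rank $m$. So in rank $m$ the cone of $\Sym^{\geq2}(Y)\to\bw^\bullet L$ has the single cohomology group $L(\Z^m)$, in degree one. A quasi-isomorphism from a projective resolution to this cone defines the differential and the morphism on $Y(\Z^m)$.

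We apply the functor $F\mapsto\bigoplus_m(F(\Z^m)\otimes E)_{\Gamma_m}$, which takes \eqref{eq:day} to the ordinary tensor product. This gives a free graded commutative algebra $R^E$ with a differential. Its cohomology is $H^E$, because $\Sym(Y)$ consists of projective modules and is quasi-isomorphic to $\St$ by Proposition \ref{prop:koszul}.

\begin{definition}
Let $R^\Q$ be the part of $R^E$ with $k=0$, and put $N^E=R^E\otimes_{R^\Q}\Q$. We write $N=N^{\Sym}$.
\end{definition}

The algebra $N^E$ is free on generators which have degree $\leq1$ and even $k\geq2$. For the linear part of the differential, the cohomology in degree one of the generators of $N$ is $\fl$, and this is induced by a morphism $N\to\bw^\bullet\fl$. By Lemma \ref{lem:free} and the Eilenberg--Moore spectral sequence, $H(N^E)=\bar H$. Thus, as graded vector spaces,
\begin{equation}\label{eq:factor}
H^E\cong H^\Q\otimes H(N^E)\,.
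\end{equation}

\begin{corollary}\label{cor:vanish}
Assume Conjecture \ref{conj:crr}. Let $k>0$ be even, and let $k>m$ or $m\leq3$. Then the cohomology of $N$ in bidegree $(m,k)$ is
\begin{enumerate}[i)]
\item of dimension $1$ and in degree $1$, if $m=1$,
\item of dimension $s_{k+2}$ and in degree $2$, if $m=2$,
\item zero, if $m=3$,
\item concentrated in degrees $\leq1$, if $m\geq4$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $h^E_k(x,t)$ be the Poincar\'e series of the part of $H(N^E)$ with coefficients $E^k$, where $x$ records the degree and $t$ the rank. For fixed $k$, Theorem \ref{thm:homology} applies to all $m<\max(k,4)$. By \eqref{eq:factor} we may divide it by the Poincar\'e series of $H^\Q$, and we get
\[
h^{\Sym}_k\equiv xt+s_{k+2}\,x^2t^2+\sum_{j\geq2}s_{k+j+2}\,x^{2-j}\,t^2\,h^{\wedge}_j\pmod{t^{\max(k,4)}}\,.
\]
The series $h^\wedge_j$ is divisible by $t^j$. A monomial of $N^{\wedge}$ with coefficients $\bw^j$ is a product of at most $j/2$ generators, so it has degree at most $j/2$. Hence the terms in the sum have rank at least $4$ and degree at most $2-j/2\leq1$.
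\end{proof}

\section{The depth-graded motivic Lie algebra}\label{sec:main}

Corollary \ref{cor:vanish} says nothing about the bidegrees with $k\leq m$ and $m\geq4$. We will get around them by dividing out an ideal. Let $\fa\subset\fd$ be the Lie subalgebra generated by the $\bar\sigma_{2n+1}$. We write $\ast$ for free products, and a subscript on a Lie algebra denotes the depth.

\begin{theorem}\label{thm:main}
Assume Conjecture \ref{conj:crr}.
\begin{enumerate}[i)]
\item The period polynomial relations generate all relations of $\fa$. We have $H_i(\fa)=0$ for $i\geq3$, and the Hilbert series of $U\fa$ is $1/(1-\OO t+\bS t^2)$.
\item For all $w$ and $m$,
\[
\dim D_m\A_w\leq\sum_{r\leq m}\,[s^wt^r]\,\frac1{1-\OO t+\bS t^2-\bS t^4}\,.
\]
\item If the coefficients of $t^4$ on the two sides of \eqref{eq:bk} agree, then \eqref{eq:bk} holds. In this case $\fd$ is the free product of $\fa$ and a free Lie algebra with $s_w$ generators of depth four in each weight $w$.
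\end{enumerate}
\end{theorem}
\begin{proof}
Let $\LL$ be the minimal Quillen model of $N$ (see \cite{Q,LV}). It is a free graded Lie algebra with a decomposable differential $\partial$, and its generators of homological degree $d-1$ are dual to the part of $H^d(N)$ of positive rank. Its homology $H_i(\LL)$ is dual to the cohomology in degree $i+1$ of the generators of $N$. Negative degrees cause no convergence problems, since all generators have positive rank and $H(N)$ is finite-dimensional in each bidegree. From the description of $N$ we get
\begin{equation}\label{eq:HL}
H_0(\LL)=\fg\,,\qquad H_i(\LL)=0\quad\text{for }i>0\,.
\end{equation}

By Corollary \ref{cor:vanish}, the generators of rank at most $3$ form two spaces: $V=\fd_1$, in degree $0$ with series $\OO t$, and $P$, in degree $1$ with series $\bS t^2$. Since $\partial P\subset[V,V]$, they generate a differential subalgebra $\LL'$.

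Let $I\subset\LL$ be the ideal generated by all generators which have negative degree or satisfy $k\leq m$. A Lie monomial of negative degree contains a generator of negative degree, and a Lie monomial with $k\leq m$ contains a generator with $k\leq m$. Therefore $\partial I\subset I$. The spaces $V$ and $P$ lie in the range $k>m$. By Corollary \ref{cor:vanish}, all other generators of $\LL/I$ have degree $0$ and rank at least $4$. Denote their span by $X$. As $\LL/I$ vanishes in negative degrees, we have $\partial X=0$ there, and so
\[
\LL/I=\LL'\ast\Lie(X)\,.
\]

i) The composite $\LL'\to\LL\to\LL/I\to\LL'$, in which the last map kills $X$, is the identity. So $H(\LL')$ injects into $H(\LL)$. By \eqref{eq:HL}, it follows that $\LL'$ is a minimal free resolution of $\Lie(V)/(\partial P)$, and that this quotient injects into $\fg$. Its image is $\fa$, by Corollary \ref{cor:embed}. Hence $H_1(\fa)=V$, $H_2(\fa)=P$ and $H_i(\fa)=0$ for $i\geq3$. In particular all relations of $\fa$ follow from the quadratic ones, which are the period polynomial relations \cite[\S1.3]{B2}. The Hilbert series of $U\fa$ is the Euler characteristic of the tensor algebra $U\LL'$.

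ii) We use the filtration considered in \cite{CGS}. The dual $U$ of $\A$ is generated by elements $\sigma_{2n+1}$ of the motivic Lie algebra which lift the $\bar\sigma_{2n+1}$. The annihilators $D^{m+1}U$ of the spaces $D_m\A$ form a multiplicative filtration of $U$.

For $\rho\in P$ let $e_\rho$ be the value of $\partial\rho$ at the $\sigma_{2n+1}$. This is a Lie element of even weight in $D^3U$. Since $\LL=\LL'$ in ranks at most $3$, we have $\fa=\fd=\fg$ in these depths. So $\fd_3$ vanishes in even weight, and $e_\rho\in D^4U$.

Let $F$ be the decreasing multiplicative filtration of $U$ generated by placing the $\sigma_{2n+1}$ in $F^1$ and the $e_\rho$ in $F^4$. Then $F^mU\subset D^mU$. The period polynomial relations hold in $\gr_FU$, which is therefore a quotient of the enveloping algebra of $\fa\ast\Lie(P)$, with $P$ now in degree zero and depth four. By i), this enveloping algebra has Hilbert series $1/(1-\OO t+\bS t^2-\bS t^4)$. The claim follows from $\dim D_m\A_w\leq\dim(U/F^{m+1}U)_w$.

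iii) Since $\fd=\fa$ in depths at most $3$, the assumption says that a graded complement $X'$ of $\fa_4$ in $\fd_4$ has series $\bS t^4$. Consider the morphism
\[
\varphi\colon\fd\subset\fg=H_0(\LL)\longrightarrow H_0(\LL/I)=\fa\ast\Lie(X)\,,
\]
which is the identity on $\fa$. The ideal $I$ has no generators of rank at most $3$. In bidegree $(4,k)$ with $k>4$ it thus lies in negative degrees, and $\varphi$ is injective there. As $X'$ has weight at least $12$, it maps injectively to $(\fa\ast\Lie(X))_4/\fa_4=X_4$. So a basis of $\varphi(X')$ is part of a system of free generators over $\fa$, and $\fa\ast\Lie(X')\to\fd$ is injective.

The enveloping algebra of $\fa\ast\Lie(X')$ has the right-hand side of \eqref{eq:bk} as its Hilbert series. At $t=1$ this becomes $1/(1-\OO)$, which is the Hilbert series of $\A$ by \cite{B1}. Hence the injection is an isomorphism in every weight.
\end{proof}

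Applying the period map to part ii) gives a statement about real numbers.

\begin{corollary}
Assume Conjecture \ref{conj:crr}. Modulo $\pi^2$ times multiple zeta values of weight $w-2$, the real multiple zeta values of weight $w$ and depth at most $m$ span a space whose dimension is at most the number in Theorem \ref{thm:main} ii).
\end{corollary}

\begin{remark}
The assumption in part iii) could be dropped if Corollary \ref{cor:vanish} were extended to show that, for all $k>0$ and $m\geq5$, the cohomology of $N$ lies in degrees $\leq0$. The proof of Theorem \ref{thm:homology} does not cover $k\leq m$, because there the exponent of $\pi_1$ need no longer be the largest one.
\end{remark}

\begin{thebibliography}{CMRR}
\bibitem[AMP]{AMP} A. Ash, J. Miller, P. Patzt, \emph{Hopf algebras, Steinberg modules, and the unstable cohomology of $SL_n(\Z)$ and $GL_n(\Z)$}, arXiv:2404.13776.
\bibitem[AR]{AR} A. Ash, L. Rudolph, \emph{The modular symbol and continued fractions in higher dimensions}, Invent. Math. 55 (1979).
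\bibitem[BC]{BC} H. Bachmann, S. Charlton, \emph{Generalized Jacobi-Trudi determinants and evaluations of Schur multiple zeta values}, European J. Combin. 87 (2020).
\bibitem[BS]{BS} A. Borel, J.-P. Serre, \emph{Corners and arithmetic groups}, Comment. Math. Helv. 48 (1973).
\bibitem[BW]{BW} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., AMS, 2000.
\bibitem[BK]{BK} D. Broadhurst, D. Kreimer, \emph{Association of multiple zeta values with positive knots via Feynman diagrams up to 9 loops}, Phys. Lett. B 393 (1997).
\bibitem[B1]{B1} F. Brown, \emph{Mixed Tate motives over $\Z$}, Ann. of Math. 175 (2012).
\bibitem[B2]{B2} F. Brown, \emph{Depth-graded motivic multiple zeta values}, Compos. Math. 157 (2021).
\bibitem[BCGP]{BCGP} F. Brown, M. Chan, S. Galatius, S. Payne, \emph{Hopf algebras in the cohomology of $\mathcal A_g$, $\GL_n(\Z)$, and $\SL_n(\Z)$}, arXiv:2405.11528.
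\bibitem[CGS]{CGS} S. Carr, H. Gangl, L. Schneps, \emph{On the Broadhurst-Kreimer generating series for multiple zeta values}, Contemp. Math. 648 (2015).
\bibitem[CMRR]{CMRR} S. Charlton, A. Matveiakin, D. Radchenko, D. Rudenko, \emph{The Hopf algebra of formal multiple polylogarithms}, arXiv:2411.15071.
\bibitem[CRR]{CRR} S. Charlton, D. Radchenko, D. Rudenko, \emph{Multiple polylogarithms and the Steinberg module}, arXiv:2505.02202.
\bibitem[C]{C} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in: Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
\bibitem[D]{D} T. Deng, \emph{Vanishing near the virtual cohomological dimension of $\SL_n(\Z)$}, arXiv:2610.39960.
\bibitem[EL]{EL} B. Enriquez, P. Lochak, \emph{Homology of depth-graded motivic Lie algebras and koszulity}, J. Th\'eor. Nombres Bordeaux 28 (2016).
\bibitem[F]{F} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
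\bibitem[FS]{FS} J. Franke, J. Schwermer, \emph{A decomposition of spaces of automorphic forms, and the Eisenstein cohomology of arithmetic groups}, Math. Ann. 311 (1998).
\bibitem[G1]{G1} A. Goncharov, \emph{Multiple polylogarithms, cyclotomy and modular complexes}, Math. Res. Lett. 5 (1998).
\bibitem[G2]{G2} A. Goncharov, \emph{The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$}, Duke Math. J. 110 (2001).
\bibitem[H]{H} I. Horozov, \emph{Cohomology of $GL_4(\Z)$ with nontrivial coefficients}, Math. Res. Lett. 21 (2014).
\bibitem[LV]{LV} J.-L. Loday, B. Vallette, \emph{Algebraic operads}, Springer, 2012.
\bibitem[MNP]{MNP} J. Miller, R. Nagpal, P. Patzt, \emph{Stability in the high-dimensional cohomology of congruence subgroups}, Compos. Math. 156 (2020).
\bibitem[MPW]{MPW} J. Miller, P. Patzt, J. Wilson, \emph{On rank filtrations of algebraic K-theory and Steinberg modules}, preprint, 2023.
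\bibitem[MM]{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.
\bibitem[PS]{PS} A. Putman, D. Studenmund, \emph{The dualizing module and top-dimensional cohomology group of $\GL_n(\mathcal O)$}, Math. Z. 300 (2022).
\bibitem[Q]{Q} D. Quillen, \emph{Rational homotopy theory}, Ann. of Math. 90 (1969).
\bibitem[X]{X} \emph{Counterexamples to Rognes' connectivity conjecture}, arXiv:2612.16744.
\end{thebibliography}

\end{document}
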